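\documentclass[10pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb, amsmath}
\usepackage[margin=3.5cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Cstar}{\mathrm{C^*}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tsr}{tsr}
\DeclareMathOperator{\bsr}{bsr}
\DeclareMathOperator{\csr}{csr}
\DeclareMathOperator{\gsr}{gsr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
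\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Stable rank and real rank for the smooth noncommutative torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every irrational $\theta$, the smooth noncommutative torus $A_\theta^\infty$ has topological stable rank one and real rank zero in its own topology: invertible elements are dense, and invertible self-adjoint elements are dense among the self-adjoint ones. The same is true of every inverse-closed completion of the Laurent polynomials, so Swan's problem has a positive answer for these algebras. The method also applies to one-frequency Schr\"odinger operators. At every irrational frequency, Cantor spectrum is generic for smooth and for analytic potentials, and it occurs for every analytic potential with positive Lyapunov exponent.
\end{abstract}

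\maketitle

\section{Introduction}Two notions of dimension for $\Cstar$-algebras are defined by approximation: the \emph{topological stable rank} of Rieffel \cite{Rie83}, and the \emph{real rank} of Brown and Pedersen \cite{BP91}. Stable rank one means that invertible elements are dense, and real rank zero is the self-adjoint analogue. The irrational rotation algebra $A_\theta$ was the test case for both. Putnam \cite{Put90} showed that it has stable rank one. Real rank zero was obtained by Choi and Elliott \cite{CE90} for some values of $\theta$, and by Blackadar, Kumjian and R{\o}rdam \cite{BKR92} for all irrational values.

In geometry and in analysis, however, one works with dense subalgebras carrying a finer topology, such as the smooth algebra $A_\theta^\infty$ or the twisted convolution algebra $\ell^1(\Z^2,\theta)$. Swan's problem \cite{Swa77} asks whether a dense, inverse-closed subalgebra has the same stable ranks as the ambient algebra. Badea \cite{Bad98} answered it for the Bass stable rank of subalgebras with a smooth functional calculus, and Nica \cite{Nic08, Nic11} answered it for the connected and the general stable ranks. For the topological stable rank, the general inequality recorded in \cite{Nic11} only bounds the rank of the subalgebra from below. The $\Cstar$-algebraic proofs do not supply an upper bound, since their perturbations are small in norm but may have large derivatives.

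We show that the smooth versions of $A_\theta$ do have topological stable rank one (Theorem~\ref{tsr1}) and real rank zero (Theorem~\ref{rr0}), for every irrational $\theta$. The first statement is a fairly short deduction from the work of Avila, Jitomirskaya and Sadel \cite{AJS14} on analytic cocycles. The second needs a new argument, and it is a statement about opening spectral gaps: it implies that a generic smooth self-adjoint element has Cantor spectrum (Corollary~\ref{cantor}).

It is harder to open gaps when only the potential of a Schr\"odinger operator
\[(H\xi)(n)=\xi(n+1)+\xi(n-1)+v(x+n\theta)\xi(n)\]
may be changed. Our method does this as well. We prove that, for every irrational $\theta$ and every real-analytic $v$, the critical and supercritical energies form a nowhere dense set (Theorem~\ref{super}). We also prove that Cantor spectrum is generic among $C^k$, $C^\infty$, or analytic potentials (Theorem~\ref{generic}). The first of these results removes the restriction on the frequency from a theorem of Goldstein and Schlag \cite{GS11}, and it contains the Ten Martini theorem \cite{AJ09}. The second was proved by Avila, Bochi and Damanik \cite{ABD09} for continuous potentials. We know of no earlier proof of any of the four theorems in this generality.

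The paper is arranged as follows. In Section~\ref{ronkin} we attach to each Laurent polynomial $a$ a lattice polygon $P(a)$. It measures the failure of $a$ to be invertible, and it can only shrink under small perturbations. Section~\ref{stablerank} treats the stable rank. In Section~\ref{boundary} we suppose that $h$ is self-adjoint and that a non-zero vertex of $P(h-E)$ persists as $E$ runs over an interval. The resolvent of $h$ then splits into two parts which continue analytically across the interval. We obtain a contradiction in two ways: by a second-order perturbation in Section~\ref{realrank}, and by a Wronskian identity in Section~\ref{schrodinger}. Both arguments average over the energy, which is why no arithmetic condition on $\theta$ appears.

\section{Conventions. Notations}
Throughout, $\theta$ is irrational. The simple $\Cstar$-algebra $A_\theta$ is generated by unitaries $U,V$ with $VU=e^{2\pi i\theta}UV$, and $\tau$ is its faithful tracial state. An element $a$ has a Fourier series $\sum a_{j,m}U^jV^m$, whose coefficients are bounded by $\|a\|$ and tend to $0$ at infinity. We identify $\Cstar(U)$ with $C(\T)$, where $\T=\R/\Z$ and $U=e^{2\pi ix}$. The trace-preserving expectation onto $C(\T)$ is denoted $\E$. Unless otherwise stated, \emph{invertible} means invertible in $A_\theta$.

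Let $\Pol$ be the $*$-algebra of Laurent polynomials in $U$ and $V$. For $\rho>0$, let $\Hol_\rho\supseteq\Pol$ consist of the finite sums $\sum_m f_m(U)V^m$ with each $f_m$ holomorphic on $e^{-\rho}<|\zeta|<e^{\rho}$. For $a\in\Hol_\rho$ and $y=(r,s)\in(-\rho,\rho)\times\R$, put
\[a^y=\sum e^{jr+ms}a_{j,m}U^jV^m .\]
The map $a\mapsto a^y$ is a homomorphism, and $(a^y)^*=(a^*)^{-y}$. The definition extends holomorphically to complex $y$. For imaginary $y$ it gives the dual action of the $2$-torus by trace-preserving automorphisms.

Let $\delta_1,\delta_2$ be the derivations multiplying $U^jV^m$ by $j$, respectively $m$. The \emph{winding vector} of a smooth invertible $b$ is $\big(\tau(b^{-1}\delta_1b),\tau(b^{-1}\delta_2b)\big)$. It depends only on the class of $b$ in $K_1(A_\theta)$ \cite{Con80}. As this group is generated by $[U]$ and $[V]$ \cite{PV80}, the winding vector lies in $\Z^2$.

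We write $\ell(a)=\tau(\log|a|)\in[-\infty,\infty)$ for the logarithm of the Fuglede--Kadison determinant \cite{FK52}. On matrices we use the trace $\mathrm{Tr}\otimes\tau$. One has $\ell(ab)=\ell(a)+\ell(b)$ and $\ell(a^*)=\ell(a)$. At an invertible $a$, the function $\ell$ is smooth, with differential $b\mapsto\re\tau(a^{-1}b)$. Along any holomorphic family, $\ell$ is plurisubharmonic (Brown \cite{Bro86}).

\section{The Ronkin function}\label{ronkin}
\begin{defn}
For a non-zero $a\in\Hol_\rho$, put
\[N_a(y)=\ell(a^y),\qquad \Omega(a)=\{y:\ a^y \textrm{ is invertible}\}.\]
\end{defn}

For commuting variables, $N_a$ is the Ronkin function and $\Omega(a)$ is the complement of the amoeba of $a$ (see \cite{PR04}). The function $N_a$ is convex, because it comes from a plurisubharmonic function which does not depend on the imaginary part of $y$. The set $\Omega(a)$ is open, and on it $\nabla N_a(y)$ is the winding vector of $a^y$.

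If the segment from $y$ to $y+t$ lies in $\Omega(a)$, then
\begin{equation}\label{shift}
\big((a^{y+t})^{-1}\big)_{j,m}=e^{\la (j,m),t\ra}\big((a^{y})^{-1}\big)_{j,m}.
\end{equation}
Indeed, both sides are holomorphic in $t$, and they agree for imaginary $t$. In particular, the Fourier coefficients of $(a^y)^{-1}$ decay exponentially.

\subsection{Cocycles}
Let $C$ be a holomorphic map from an annulus $r_1<\log|\zeta|<r_2$ to $\mathrm{GL}_d(\C)$. Denote by $L_1(r)\geq\dots\geq L_d(r)$ the Lyapunov exponents of the cocycle $C_r(x)=C(e^{r+2\pi ix})$ over the rotation $x\mapsto x+\theta$, and put $L^k=L_1+\dots+L_k$. The following theorem is the one deep result that we use. It is due to Avila \cite{Avi15} for $\mathrm{SL}_2(\C)$, and to Avila, Jitomirskaya and Sadel \cite[\S1]{AJS14} in general.

\begin{thm}\label{AJS}
a) Each $L^k$ is convex and piecewise affine, with a discrete set of corners.

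b) If $1\leq k<d$, $L_k(r)>L_{k+1}(r)$, and $L^k$ is affine near $r$, then $C_r$ is $k$-dominated. In particular, $\C^d$ has a continuous invariant splitting into two subbundles, on which the Lyapunov exponents are $L_1(r),\dots,L_k(r)$, respectively $L_{k+1}(r),\dots,L_d(r)$.
\end{thm}

Now let $a=\sum_{m=p}^qf_m(U)V^m\in\Hol_\rho$, with $f_p$ and $f_q$ non-zero, and put $d=q-p$. Let $J(a)$ be the set of $r\in(-\rho,\rho)$ such that $f_pf_q$ has no zero on the circle $|\zeta|=e^r$; its complement is discrete. Over each component of $J(a)$ we have the companion matrix $C$. Its superdiagonal entries are $1$, its last row is $-(f_p,\dots,f_{q-1})/f_q$, and its other entries vanish. Formula \eqref{thouless} below is a version of the Thouless formula; compare Deninger \cite{Den11}.

\begin{prop}\label{tropical}
Let $a\in\Hol_\rho$ be non-zero.

a) $\Omega(a)$ is dense in $(-\rho,\rho)\times\R$, and $N_a$ is finite and continuous.

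b) For $r\in J(a)$ we have
\begin{equation}\label{thouless}
N_a(r,s)=\int_\T\log|f_q(e^{r+2\pi ix})|\,dx+ps+\sum_{i=1}^d\max\{L_i(r),s\}.
\end{equation}

c) If $r\in J(a)$ and $N_a$ is affine near $y=(r,s)$, then $y\in\Omega(a)$.
\end{prop}

\begin{proof}
Multiplying by $V^{-p}$, we may assume that $p=0$. The case $d=0$ is clear, so let $d\geq1$. Fix $y=(r,s)$ with $r\in J(a)$, and put $T=e^sV$. Let $Q$ be the lower triangular matrix with entries $Q_{ik}=T^{i-k}$ for $i\geq k$. For $i<d$, the $i$-th row of $(T-C_r)Q$ has a single non-zero entry, namely $-1$ in position $i+1$. The last row begins with $f_q(e^rU)^{-1}a^y$. Hence $a^y$ is invertible if and only if $T-C_r$ is invertible, and
\[N_a(y)=\ell(f_q(e^rU))+\ell(T-C_r).\]

Call $y$ \emph{good} if $s$ is not one of the $L_i(r)$ and if $L^k$ is affine near $r$, where $k$ is the number of exponents larger than $s$ (and $L^0=0$). Let $y$ be good. Complex vector bundles over $\T$ are trivial. So Theorem~\ref{AJS} provides a continuous $B:\T\to\mathrm{GL}_d(\C)$ with
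\[B(x+\theta)^{-1}C_r(x)B(x)=C'(x)\oplus C''(x),\]
where $C'$ carries the $k$ largest exponents. If $k$ is $0$ or $d$, one block is absent. Multiplying $T-C_r$ by $B(\cdot+\theta)^{-1}$ and $B$ does not change $\ell$, and it produces the two blocks
\[T-C'=-C'\big(1-e^s(V^{-1}C')^{-1}\big),\qquad T-C''=T\big(1-e^{-s}V^{-1}C''\big).\]
The norm of $(V^{-1}C'')^n$ is the supremum norm of the $n$-th iterate of $C''$. By unique ergodicity \cite{Fur97}, the spectral radius of $V^{-1}C''$ is therefore $e^{L_{k+1}(r)}$. Likewise, that of $(V^{-1}C')^{-1}$ is $e^{-L_k(r)}$. So both parentheses have the form $1-b$, where $b$ has spectral radius less than $1$. All positive powers of $b$ have trace $0$, whence $\ell(1-b)=0$. Thus $a^y$ is invertible, and
\[\ell(T-C_r)=\int_\T\log|\det C'|+(d-k)s=L^k(r)+(d-k)s.\]
This is \eqref{thouless} at $y$.

Good points are dense by Theorem~\ref{AJS}~a). Hence $\Omega(a)$ is dense, and the convex function $N_a$ is finite and continuous. Formula \eqref{thouless} extends to all $r\in J(a)$ by continuity.

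Finally, let $N_a$ be affine near $y$. As a function of $s$, the right-hand side of \eqref{thouless} has a corner at each $L_i(r)$, so $s$ is none of these. The integral in \eqref{thouless} is locally affine on $J(a)$, by Jensen's formula. It follows that $L^k$ is affine near $r$, so $y$ is good.
\end{proof}

\subsection{The polygon}
Let $P(a)\subseteq\R^2$ be the subdifferential of $N_a$ at the origin. If $a$ is invertible, then $P(a)$ is a single point. If $a$ is self-adjoint, then $N_a$ is even and $P(a)=-P(a)$.

\begin{lem}\label{polygon}
Let $a\in\Hol_\rho$ be non-zero.

a) $P(a)$ is the convex hull of a finite subset of $\Z^2$, and for $y$ near $0$ we have
\[N_a(y)=N_a(0)+\max_{\mu\in P(a)}\la\mu,y\ra.\]

b) There are a finite set $Y$ and $\e>0$ such that $P(a+b)\subseteq P(a)$ whenever $b\in\Hol_\rho$ satisfies $\|b^y\|<\e$ for all $y\in Y$.
\end{lem}

\begin{proof}
a) On a small disk around $0$ the function $N_a$ is Lipschitz. So only finitely many gradients, all in $\Z^2$, occur at points of $\Omega(a)$ in this disk. By convexity, each of them belongs to a unique supporting affine function. The maximum of these functions equals $N_a$ on a dense subset of the disk, hence on the whole disk. Near $0$, only those which agree with $N_a$ at $0$ matter.

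b) Choose a finite set $Y\subseteq\Omega(a)$, inside the neighborhood from a), such that every $\mu\in\Z^2$ satisfying
\[\la\mu,y\ra\leq\max_{\mu'\in P(a)}\la\mu',y\ra\qquad(y\in Y)\]
lies in $P(a)$. This is possible because $\Omega(a)$ is dense. A few points confine $\mu$ to a bounded set, and one more point excludes each remaining lattice point outside $P(a)$.

For small $\e$ and $y\in Y$, the element $(a+b)^y$ is invertible and has the same winding vector as $a^y$. By convexity, every $\mu\in P(a+b)$ satisfies
\[\la\mu,y\ra\leq\la\nabla N_{a+b}(y),y\ra=\la\nabla N_a(y),y\ra=\max_{\mu'\in P(a)}\la\mu',y\ra.\]
So the vertices of $P(a+b)$ lie in $P(a)$.
\end{proof}

\section{Topological stable rank}\label{stablerank}
\begin{defn}
A \emph{smooth completion} is a Fr\'echet $*$-algebra $\A$ with $\Pol\subseteq\A\subseteq A_\theta$, such that $\Pol$ is dense in $\A$, the inclusion $\A\hookrightarrow A_\theta$ is continuous, and every element of $\A$ which is invertible in $A_\theta$ is invertible in $\A$.
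\end{defn}

\begin{ex}
The algebra $A_\theta^\infty$ of rapidly decreasing Fourier series is a smooth completion \cite{Con80}. So is the algebra $\ell^1(\Z^2,\theta)$ of absolutely convergent series, and so are its weighted versions, for weights such as $(1+|j|+|m|)^t$ with $t>0$ or $\exp(|j|+|m|)^\beta$ with $0<\beta<1$ (Gr\"ochenig and Leinert \cite{GL04}).
\end{ex}

\begin{thm}\label{tsr1}
Every non-zero $a\in\Pol$ is a limit of invertible Laurent polynomials which involve the same monomials as $a$. Consequently, $\tsr\A=1$ for every smooth completion $\A$.
\end{thm}

\begin{proof}
By Proposition~\ref{tropical}, there are $y_n\in\Omega(a)$ with $y_n\to0$. Then $a^{y_n}\to a$ within a finite-dimensional subspace of $\Pol$, hence in $\A$.
\end{proof}

Together with \cite[\S3 and \S10]{Nic11}, this shows that a Banach smooth completion has the same four stable ranks as $A_\theta$, namely $\bsr=\tsr=\gsr=1$ and $\csr=2$.

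\begin{rem}
Inverse-closedness is needed. Consider the completion of $\Pol$ in the norm $\sum|a_{j,m}|e^{|j|+|m|}$, and let $a$ be close to $U-1$. Then $a^{(1,0)}$ and $a^{(-1,0)}$ have different winding vectors. So $a^y$ is not invertible for some $y$ on the segment between these points, and $a$ has no inverse in the completion.
\end{rem}

\section{Boundary values}\label{boundary}
The perturbation $a\mapsto a^y$ destroys self-adjointness, so it cannot be used for the real rank. It will serve instead as a tool for studying the resolvent.

\subsection{Removable functions}
Let $D=\{|z|<\eta\}$ and $I=D\cap\R$. Let $D^\pm$ be the upper and the lower half-disk, and let $\sigma(z)$ be the sign of $\im z$. A holomorphic function $f$ on $D\setminus I$ is \emph{moderate} if $|f(z)|\leq C|\im z|^{-p}$ for some $C,p\geq1$. It is \emph{removable} if it extends holomorphically to $D$.

Each $\varphi\in C_c^\infty(I)$ has an extension $\tilde\varphi\in C_c^\infty(D)$ such that $\bar\partial\tilde\varphi$ vanishes to infinite order on $I$. For small $\e>0$, Stokes' theorem gives
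\begin{equation}\label{stokes}
\int\varphi(E)f(E\pm i\e)\,dE=\pm2i\int_{D^\pm}f(z\pm i\e)\,\bar\partial\tilde\varphi(z)\,dA(z).
\end{equation}
For moderate $f$, these integrals are bounded in terms of $C$, $p$ and $\varphi$ only, and they converge as $\e\to0$. We use two standard facts.

\begin{itemize}
\item[(R1)] A moderate function is removable if and only if its two distributional boundary values on $I$ agree \cite[Thms.~3.1.11 and 3.1.12]{Hor90}.
\item[(R2)] Removable functions which are moderate with the same $C$ and $p$ are bounded on each compact subset of $D$ by a fixed multiple of $C$. Hence a sequence of such functions which converges pointwise on $D\setminus I$ converges locally uniformly on $D$, and its limit is removable.
\end{itemize}
For (R2), note that $|f|^{1/(2p)}$ is subharmonic and that $|\im z|^{-1/2}$ is integrable.

\subsection{Splitting the resolvent}
Consider the following set-up:
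\begin{itemize}
\item[($\ddagger$)] $h\in\Hol_\rho$ is self-adjoint, $y\in\Omega(h)$, the vector $\nu=\nabla N_h(y)$ is non-zero, $2\eta\|(h^y)^{-1}\|<1$, and $\nu\in P(h-E)$ for all $E\in I$.
\end{itemize}
Put
\[G(z)=(h-z)^{-1}\quad(z\in D\setminus I),\qquad\Gamma_\pm(z)=(h^{\pm y}-z)^{-1}\quad(z\in D).\]
The functions $\Gamma_\pm$ are holomorphic and bounded on $D$, and $\Gamma_+(z)^*=\Gamma_-(\bar z)$. Let $G_\pm(z)$ be the formal series in $U,V$ with coefficients
\[G_\pm(z)_{j,m}=e^{\mp\la(j,m),y\ra}\,\Gamma_\pm(z)_{j,m}.\]
Thus $G$, $G_+$ and $G_-$ are three formal inverses of $h-z$. Define formal series $R(z)$ and $S(z)$ by
\begin{equation}\label{RS}
R=\begin{cases}G-G_-&\textrm{on }D^+\\ G_+-G&\textrm{on }D^-\end{cases}
\qquad\qquad
S=\begin{cases}G-G_+&\textrm{on }D^+\\ G_--G&\textrm{on }D^-.\end{cases}
\end{equation}

Part a) of the next proposition is a counterpart of the reflectionless property in Kotani theory \cite{Kot84}. Analytic continuation across a hypothetical interval of spectrum is also the starting point of \cite{AJ09} and \cite{GJY23}.

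\begin{prop}\label{split}
Assume $(\ddagger)$.

a) All coefficients $R_{j,m}$ and $S_{j,m}$ are removable.

b) The product $R_{0,0}S_{0,0}$ is not identically zero on $D$.

c) Let $w\in\Pol$ be self-adjoint. Suppose that there is $\lambda_0>0$ such that $\nu\in P(h+\lambda w-E)$ for all $E\in I$ and all real $|\lambda|<\lambda_0$. Then
\[\sigma\cdot\Big[\tau\big((Gw)^2\big)-\tfrac12\tau\big((\Gamma_+w^y)^2\big)-\tfrac12\tau\big((\Gamma_-w^{-y})^2\big)\Big]\]
is removable.
\end{prop}

\begin{proof}
For $b\in\Hol_\rho$ with $\|b^y\|\,\|(h^y)^{-1}\|<1$, put
\[u(b)=N_{h+b}(0)-N_{h+b}(y)+\la\nu,y\ra .\]
The gradient of $N_{h+b}$ at $y$ is still $\nu$. By convexity $u(b)\geq0$, and equality holds if and only if $\nu\in P(h+b)$.

Fix a self-adjoint $w\in\Pol$ and a non-negative $\varphi\in C_c^\infty(I)$. For small real $\lambda$ and small $\e\geq0$, put
\[\Phi_\e(\lambda)=\int\varphi(E)\,u(\lambda w-E-i\e)\,dE .\]
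For self-adjoint $a$, the number $\ell(a-i\e)$ decreases to $\ell(a)$ as $\e\downarrow0$. Hence $\Phi_\e\to\Phi_0$ pointwise. For $k=1,2,3$ and $z\in D^+$, the derivative $\partial_\lambda^k\,u(\lambda w-z)$ is $(-1)^{k-1}(k-1)!$ times the real part of
\[\tau\Big(\big((h+\lambda w-z)^{-1}w\big)^k\Big)-\tau\Big(\big((h^y+\lambda w^y-z)^{-1}w^y\big)^k\Big).\]
This is holomorphic in $z$, and it is $O((\im z)^{-k})$ uniformly in $\lambda$. By \eqref{stokes}, the first three derivatives of $\Phi_\e$ are bounded uniformly in $\e$ and $\lambda$. So $\Phi_0$ is of class $C^2$, and its first two derivatives are the limits of those of $\Phi_\e$.

For $k=1,2$, put
\[F_k=\tau\big((Gw)^k\big)-\tfrac12\tau\big((\Gamma_+w^y)^k\big)-\tfrac12\tau\big((\Gamma_-w^{-y})^k\big).\]
Using $G(z)^*=G(\bar z)$ and $\Gamma_+(z)^*=\Gamma_-(\bar z)$ to write out the real parts, we get
\[2(-1)^{k-1}\Phi_0^{(k)}(0)=\lim_{\e\downarrow0}\int\varphi(E)\big(F_k(E+i\e)+F_k(E-i\e)\big)\,dE.\]
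By (R1), $\sigma F_k$ is removable provided that $\Phi_0^{(k)}(0)=0$ for every $\varphi\geq0$.

a) We have $\Phi_0\geq0$, and $\Phi_0(0)=0$ by $(\ddagger)$. Thus $\Phi_0'(0)=0$, and $\sigma F_1$ is removable. But $2\sigma F_1$ is the constant coefficient of $(R+S)w$, and the self-adjoint polynomials span $\Pol$. So all coefficients of $R+S$ are removable. Those of $R-S=G_+-G_-$ are removable as well.

b) For $z\in D\setminus I$, the element $h-z$ is homotopic to a scalar through invertibles. So $P(h-z)=\{0\}$, and $u(-z)>0$. On the other hand, $u(-E\pm i\e)\to u(-E)=0$ as $\e\to0$. Therefore the harmonic function $u(-z)$ is non-constant on each of $D^+$ and $D^-$. Now $2\partial_z\,u(-z)=\tau(\Gamma_+)-\tau(G)$, which equals $-S_{0,0}$ on $D^+$ and $R_{0,0}$ on $D^-$. So neither of the holomorphic functions $R_{0,0}$, $S_{0,0}$ vanishes identically on $D$.

c) Here $\Phi_0$ vanishes near $0$, so $\Phi_0''(0)=0$.
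\end{proof}

\section{Real rank}\label{realrank}
We first show that a non-zero vertex cannot survive all small perturbations by functions of $U$. The idea of passing from smooth to rough perturbations by averaging over the energy comes from Avila's work \cite{Avi11} on the density of positive Lyapunov exponents. The rough perturbations used here are rapidly oscillating ones, and they imitate a weak random potential.

\begin{prop}\label{unstable}
Assume $(\ddagger)$, with $y=(0,t)$. Then the hypothesis of Proposition~\ref{split}~c) fails for some real trigonometric polynomial $w\in C(\T)$.
\end{prop}

\begin{proof}
Suppose that it holds for all such $w$. Note that $w^{\pm y}=w$. Let $f\in C(\T)$ be a real trigonometric polynomial, and put $w_n=f\cdot(U^n+U^{-n})$. For every $b\in A_\theta$ we have
\begin{equation}\label{cesaro}
\lim_{M\to\infty}\frac1M\sum_{n=1}^M\tau\big((bw_n)^2\big)=2\int_\T f^2\,\E(b)^2 .
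\end{equation}
Indeed, put $c=bf$. The Ces\`aro means of $U^{\pm n}cU^{\mp n}$ tend to $\E(c)$, because $\theta$ is irrational. The terms $\tau(cU^{\pm n}cU^{\pm n})$ tend to $0$. Both assertions are checked on Laurent polynomials, and then extended by continuity.

Put $\gamma=\E(G)$ and $\gamma_\pm=\E(\Gamma_\pm)$; these are functions of $z$ and $x$. Apply Proposition~\ref{split}~c) to each $w_n$. The norms $\|w_n\|$ are bounded, so (R2) and \eqref{cesaro} show that
\[\sigma\int_\T f^2\,\big(\gamma^2-\tfrac12\gamma_+^2-\tfrac12\gamma_-^2\big)\,dx\]
is removable. The squares $f^2$ span all trigonometric polynomials. We may thus replace $f^2$ by a Fej\'er kernel centered at any $x\in\T$. By (R2) again, $\sigma\cdot(\gamma^2-\tfrac12\gamma_+^2-\tfrac12\gamma_-^2)$ is removable for each fixed $x$. In the same way, Proposition~\ref{split}~a) shows that
\[X=\sigma\cdot\big(\gamma-\tfrac12(\gamma_++\gamma_-)\big)\]
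is removable for each fixed $x$.

Let $\Delta=(\gamma-\gamma_+)(\gamma-\gamma_-)$. We have the two identities
\[\Delta=X^2-\tfrac14(\gamma_+-\gamma_-)^2,\qquad
\sigma\Delta=\sigma\cdot\big(\gamma^2-\tfrac12\gamma_+^2-\tfrac12\gamma_-^2\big)-(\gamma_++\gamma_-)X .\]
So $\Delta$ and $\sigma\Delta$ are both removable, which forces $\Delta=0$.

Fix $z\in D^+$. By \eqref{shift}, the two factors of $\Delta$ are real-analytic functions of $x$, so one of them vanishes identically. Their integrals over $\T$ are $S_{0,0}(z)$ and $R_{0,0}(z)$. Hence $R_{0,0}S_{0,0}=0$ on $D^+$, contrary to Proposition~\ref{split}~b).
\end{proof}

A subset of a real affine space is \emph{finitely open} if it meets each finite-dimensional affine subspace in an open set. An open subset of a topological vector space is finitely open.

\begin{lem}\label{minimal}
Let $W\subseteq\Pol_\sa$ be a real subspace containing $1$, and let $O$ be a non-empty, finitely open subset of a coset of $W$ in $\Pol_\sa$. Then there are a non-zero $h\in O$ and $\eta>0$ with the following property: for every $w\in W$ there is $\lambda_0>0$ such that
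\[P(h+\lambda w-E)=P(h)\qquad(|E|\leq\eta,\ |\lambda|\leq\lambda_0).\]
\end{lem}

\begin{proof}
Choose a non-zero $h\in O$ for which $P(h)$ contains as few lattice points as possible. Take $Y$ and $\e$ from Lemma~\ref{polygon}~b). Choose $\eta<\min\{\e,\|h\|\}$ such that $h-E\in O$ for $|E|\leq\eta$. Let $w\in W$. By compactness, if $|\lambda|$ is small and $|E|\leq\eta$, then $h+\lambda w-E$ is a non-zero element of $O$ whose polygon is contained in $P(h)$. By minimality the two polygons have the same lattice points, so they are equal.
\end{proof}

\begin{thm}\label{rr0}
Every non-empty, finitely open subset of $\Pol_\sa$ contains an invertible element. Consequently, in every smooth completion $\A$, the invertible self-adjoint elements are dense in $\A_\sa$.
\end{thm}

\begin{proof}
Let $O$ be such a subset. Take $h$ and $\eta$ from Lemma~\ref{minimal}, with $W=\Pol_\sa$. We claim that $P(h)=\{0\}$.

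Suppose not. As $P(h)$ is symmetric, its vertices are non-zero. Choose a primitive vector $e\in\Z^2$ such that $\la\cdot,e\ra$ is injective on the set of exponents occurring in $h$, and on the set of vertices of $P(h)$. Any positively oriented basis of $\Z^2$ gives a pair of monomials which generate $\Pol$ and satisfy the same relation as $U,V$. Passing to such a pair changes $N_h$ and $P(h)$ by the corresponding linear substitutions. So we may assume that $e=(0,1)$.

Now each power of $V$ occurs in at most one monomial of $h$, whence $0\in J(h)$. Also, a single vertex $\nu$ of $P(h)$ has the largest second coordinate. For small $t>0$, Lemma~\ref{polygon}~a) shows that $N_h$ is affine near $y=(0,t)$, with gradient $\nu$. By Proposition~\ref{tropical}~c), $y\in\Omega(h)$. After decreasing $\eta$, the set-up $(\ddagger)$ is in force, and the hypothesis of Proposition~\ref{split}~c) holds for every $w\in\Pol_\sa$. This contradicts Proposition~\ref{unstable}, and the claim follows.

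Return to the original generators. Let $d$ exceed the degree of $h$ in $V$, and put $h'=h+\lambda(V^d+V^{-d})$ with $\lambda>0$ small. Then $h'\in O$ and $P(h')=\{0\}$, so $N_{h'}$ is constant near the origin. Furthermore, $0\in J(h')$. By Proposition~\ref{tropical}~c), $h'$ is invertible.
\end{proof}

A property is \emph{generic} in a Fr\'echet space if it holds on a dense $G_\delta$ subset.

\begin{cor}\label{cantor}
Let $\mathcal X$ be a real Fr\'echet space, continuously included in $(A_\theta)_\sa$ and containing $\Pol_\sa$ as a dense subspace. Then a generic element of $\mathcal X$ has a Cantor set as its spectrum.
\end{cor}

\begin{proof}
For each rational $E$, the set of $h\in\mathcal X$ with $h-E$ invertible is open, and it is dense by Theorem~\ref{rr0}. So the generic spectrum is nowhere dense.

It remains to rule out isolated points. As $\tau$ is faithful, these are atoms of the spectral measure of $h$ with respect to $\tau$. The set of $h$ whose atoms all have mass less than $1/n$ is open. It contains every non-scalar $h\in\Pol_\sa$, because $\ell(h-E)>-\infty$ for all $E$ by Proposition~\ref{tropical}~a). So it is dense.
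\end{proof}

The corollary applies to the self-adjoint part of every smooth completion. It also applies to spaces of analytic elements, which are not inverse-closed.

\section{Schr\"odinger operators}\label{schrodinger}
For a real $v\in C(\T)$, put $H=H_v=V+V^*+v$. Each $x\in\T$ gives a faithful representation of $A_\theta$ on $\ell^2\Z$, by
\[(U\xi)(n)=e^{2\pi i(x+n\theta)}\xi(n),\qquad (V\xi)(n)=\xi(n+1).\]
In this representation, $H$ is the operator from the introduction.

Let $v$ be real-analytic, so that $H\in\Hol_\rho$ for some $\rho>0$. For $E\in\R$, the companion matrix of $H-E$ is the usual transfer matrix. Its Lyapunov exponents are $\pm L(E,r)$, where $L(E,r)\geq0$. We have $J(H-E)=(-\rho,\rho)$, and \eqref{thouless} reads
\begin{equation}\label{Nschr}
N_{H-E}(r,s)=\max\{L(E,r),|s|\}.
\end{equation}
Write $L(E)=L(E,0)$. Avila's \emph{acceleration} $\omega(E)$ is the right derivative at $0$ of the even function $r\mapsto L(E,r)$. Equivalently, it is the largest first coordinate of a point of $P(H-E)$. By Lemma~\ref{polygon}, $\omega$ is integer-valued and upper semicontinuous.

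The energies with $\omega(E)>0$ belong to the spectrum. They are called \emph{supercritical} if $L(E)>0$, and \emph{critical} if $L(E)=0$ \cite{Avi15}. By \eqref{Nschr} and Proposition~\ref{tropical}~c), we also have:
\begin{equation}\label{uh}
\textrm{if $L(E)>0$ and $\omega(E)=0$, then $H-E$ is invertible.}
\end{equation}

\begin{thm}\label{super}
Let $\theta$ be irrational and let $v$ be real-analytic. Then the closed set $\{E:\omega(E)>0\}$ is nowhere dense. In particular, if $L>0$ on the spectrum of $H$, then the spectrum is a Cantor set.
\end{thm}

Goldstein and Schlag \cite{GS11} proved Cantor spectrum in the regime $L>0$ for almost every frequency. Ge, Jitomirskaya and You \cite{GJY23} treated all irrational frequencies for a class of operators whose relevant acceleration is one. Their proof develops Puig's argument \cite{Pui04}, which rests on the constancy of the Wronskian. So does ours. We apply the Wronskian to the formal series $R$ and $S$ instead of eigenfunctions, and integration over the energy makes their product meaningful.

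\begin{proof}
The second assertion follows from the first and \eqref{uh}. There are no isolated points, because $\ell(H-E)$ is always finite.

Suppose that $\omega>0$ on an open interval. Near a point where it is smallest, $\omega$ equals a constant $k\geq1$, by semicontinuity. Adding a constant to $v$, we may take this point to be $0$. For small $r>0$, formula \eqref{Nschr} shows that $N_H$ is affine near $y=(r,0)$, with gradient $\nu=(k,0)$. Thus $y\in\Omega(H)$. For small $E$, the polygon $P(H-E)$ is symmetric about the first axis and its largest first coordinate is $k$, so it contains $\nu$. Hence $(\ddagger)$ holds for $h=H$ and a small $\eta$. We keep the notations of Section~\ref{boundary}. All constants below are independent of the Fourier indices.

\smallskip
\emph{Step 1: estimates.} By definition, $|G_\pm(z)_{j,m}|\leq Ce^{\mp jr}$. Since $\|H^{(t,0)}-H\|=O(|t|)$, there is $0<c\leq r/\eta$ such that $\|(H^{(t,0)}-z)^{-1}\|\leq2/|\im z|$ whenever $|t|\leq c|\im z|$. Then \eqref{shift} yields the Combes--Thomas estimate
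\[|G(z)_{j,m}|\leq2|\im z|^{-1}e^{-c|j||\im z|}.\]
By \eqref{RS} and (R2), on each compact subset of $D$ we have
\begin{equation}\label{crude}
|R_{j,m}|+|S_{j,m}|\leq Ce^{r|j|}.
\end{equation}
For fixed $j$, the coefficients $R_{j,m}$ and $S_{j,m}$ tend to $0$ on $D\setminus I$ as $|m|\to\infty$. By (R2), they do so locally uniformly on $D$.

Next, suppose that $j\geq0\geq j'$. On $D^-$ we have $R=G_+-G$ and $S=G_--G$, so
\[|R_{j,m}(z)S_{j',m'}(z)|\leq C|\im z|^{-2}e^{-c(|j|+|j'|)|\im z|}.\]
If $j\leq0\leq j'$, the same bound holds on $D^+$. Apply \eqref{stokes} on the appropriate half-disk, let $\e\to0$, and use $\bar\partial\tilde\varphi=O(|\im z|^3)$. For $\varphi\in C_c^\infty(I)$ we obtain
\[\Big|\int\varphi\,R_{j,m}S_{j',m'}\,dE\Big|\leq C_\varphi(1+|j|+|j'|)^{-2}\qquad(jj'\leq0).\]
When $jj'>0$ we use \eqref{crude} instead. Altogether, for every $l\in\Z$,
\begin{equation}\label{summable}
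\sum_{j+j'=l}\ \sup_{m,m'}\Big|\int\varphi\,R_{j,m}S_{j',m'}\,dE\Big|\leq C_\varphi(1+|l|)e^{r|l|}.
\end{equation}

\smallskip
\emph{Step 2: a pairing.} For $n,n'\in\Z$, define the matrix entry
\[R(n,n')=\sum_jR_{j,n'-n}(E)\,e^{2\pi ij(x+n\theta)},\]
a formal Fourier series in $x$ depending on $E\in I$. Define $S(n,n')$ in the same way. Since $G$ and $G_\pm$ are formal inverses of $H-z$, we have $(H-z)R=(H-z)S=0$ on $D\setminus I$. By \eqref{crude}, and because $r<\rho$, these equations extend to $I$. With $\kappa_n(E,x)=E-v(x+n\theta)$, they say that
\begin{equation}\label{eigen}
R(n+1,n')+R(n-1,n')=\kappa_nR(n,n'),
\end{equation}
and likewise for $S$.

Let $\mathcal T$ be the span of the functions $\varphi(E)f(x)$, where $\varphi\in C_c^\infty(I)$ and the Fourier coefficients of $f$ are $O(e^{-r'|l|})$ for some $r'>r$. This space is stable under multiplication by each $\kappa_n$. For $\psi\in\mathcal T$, an entry $A$ of $R$, and an entry $B$ of $S$, put
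\[\la\psi;A,B\ra=\sum_{j,j'}\int\psi_{-j-j'}(E)A_j(E)B_{j'}(E)\,dE,\]
where subscripts denote Fourier coefficients in $x$. By \eqref{summable}, the series is dominated by a convergent series which does not depend on the chosen entries. This has two consequences. First, by Step 1 and dominated convergence,
\begin{equation}\label{decay}
\la\psi;R(n,n'),B\ra\to0\quad\textrm{as }|n-n'|\to\infty,
\end{equation}
even if the entry $B$ varies as well. Second, the triple series obtained by inserting the Fourier series of $\kappa_n$ also converges absolutely. So we may rearrange it, and
\begin{equation}\label{move}
\la\psi;\kappa_nA,B\ra=\la\kappa_n\psi;A,B\ra=\la\psi;A,\kappa_nB\ra.
\end{equation}

\smallskip
\emph{Step 3: the Wronskian.} Fix $m\geq0$. By \eqref{eigen} and \eqref{move}, the number
\[\la\psi;R(n+1,0),S(n,m)\ra-\la\psi;R(n,0),S(n+1,m)\ra\]
does not depend on $n$. By \eqref{decay}, it is zero. Now consider
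\[K_n(\psi)=\la\psi;R(n,0),S(0,m)\ra-\la\psi;R(0,0),S(n,m)\ra .\]
Clearly $K_0=0$, and we have just seen that $K_1=0$. Furthermore,
\[K_{n+1}(\psi)+K_{n-1}(\psi)=K_n(\kappa_n\psi)\]
by \eqref{eigen} and \eqref{move}. So $K_n=0$ for all $n\geq0$. Taking $n=m$ and $\psi=\varphi(E)$, we get
\[\la\varphi;R(m,0),S(0,m)\ra=\la\varphi;R(0,0),S(m,m)\ra=\sum_je^{-2\pi ijm\theta}\int\varphi\,R_{j,0}S_{-j,0}\,dE .\]
The left-hand side tends to $0$ as $m\to\infty$, by \eqref{decay}. The series on the right converges absolutely. Since $\theta$ is irrational, its Ces\`aro means over $m$ tend to the term with $j=0$. Therefore $\int\varphi\,R_{0,0}S_{0,0}\,dE=0$ for all $\varphi\in C_c^\infty(I)$. This contradicts Proposition~\ref{split}~b).
\end{proof}

\begin{ex}
Let $v(x)=2\lambda\cos2\pi x$ with $\lambda\geq1$. Then $\omega=1$ on the spectrum \cite{Avi15}, so the spectrum is a Cantor set. By Aubry duality, the same holds for $0<\lambda<1$. This recovers the Ten Martini theorem of Avila and Jitomirskaya \cite{AJ09}.
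\end{ex}

The remaining, subcritical, part of the spectrum can contain intervals, as $v=0$ shows. There we perturb the potential.

\begin{thm}\label{generic}
Let $\theta$ be irrational. Let $\mathcal V$ be a real Fr\'echet space, continuously included in $C(\T,\R)$ and containing the real trigonometric polynomials as a dense subspace. Then, for each $E\in\R$, the set of $v\in\mathcal V$ with $H_v-E$ invertible is open and dense. For generic $v\in\mathcal V$, the spectrum of $H_v$ is a Cantor set.
\end{thm}

One may take $\mathcal V=C^k(\T,\R)$ with $0\leq k\leq\infty$, or the space of real-analytic potentials which extend holomorphically to a given strip. The case $k=0$ is contained in \cite{ABD09}. For small analytic potentials and Diophantine frequencies, generic Cantor spectrum goes back to Eliasson \cite{Eli92}, in the continuous setting.

\begin{proof}
Openness is clear. For density, let $O\subseteq\mathcal V$ be non-empty and open. Let $W$ be the space of real trigonometric polynomials in $U$, and apply Lemma~\ref{minimal} to the set $\{H_v-E:v\in O\cap W\}$. We get $h=H_v-E$ with $v\in O$, whose polygon is unchanged by the perturbations described in the lemma.

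Suppose that $L(E)=0$. By \eqref{Nschr}, we have $N_h(r,s)=s$ near $y=(0,1)$, and $N_h(0)=0$. So $y\in\Omega(h)$, and $\nu=(0,1)$ belongs to $P(h)$. After decreasing $\eta$, we have $(\ddagger)$, and the hypothesis of Proposition~\ref{split}~c) holds for all $w\in W$. This contradicts Proposition~\ref{unstable}. Hence $L(E)>0$.

Since $P(h-E')=P(h)$ for small $E'$, the acceleration is constant near $E$. By Theorem~\ref{super}, it is zero. Now \eqref{uh} says that $h$ is invertible, which proves density. The last assertion follows as in Corollary~\ref{cantor}.
\end{proof}

Our results are confined to two generators, because Theorem~\ref{AJS} is a one-frequency phenomenon. For Schr\"odinger operators with several frequencies, the spectrum is often an interval \cite{GSV19}. This suggests that Theorem~\ref{rr0} fails in higher dimensions, but we have no proof of that.

\begin{prob}
Which simple noncommutative tori of dimension at least $3$ have a smooth subalgebra of topological stable rank one? Which have one of real rank zero?
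\end{prob}

Here the smooth subalgebra is meant to be that of rapidly decreasing Fourier series. We also leave open the equality $\tsr\ell^1\Gamma=\tsr\mathrm{C^*_r}\Gamma$ for groups of polynomial growth, proposed in \cite{Nic11}. Theorem~\ref{tsr1} proves its twisted analogue for $\Z^2$ with an irrational twist.

\end{document}
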